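# Disordered chiral strips at criticality: sharp fractional-moment decay, transport and entanglement

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shapiro proved fractional-moment localization for disordered chiral strips at nonzero energies, and at zero energy when no Lyapunov exponent vanishes. We treat the remaining critical case, for every strip width and under weaker hypotheses. His zero-energy condition is necessary as well as sufficient. At criticality the optimal decay rate is asymptotic to $\pi^2\sigma^2/(2\log^2|E|)$. We also obtain the exact asymptotics of the density of states, the tail of the Fermi projection, the transport moments and the entanglement entropy. The last of these is the Refael–Moore law.

## 1. Setting and results

Let $\mathbb K\in\{\mathbb R,\mathbb C\}$. Let $T_x\in GL_N(\mathbb K)$, $x\in\mathbb Z$, be independent, with laws depending only on the parity of $x$. On $\ell^2(\mathbb Z;\mathbb C^N)$ consider
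$$(H\psi)_x=T_{x+1}^*\psi_{x+1}+T_x\psi_{x-1}.$$
By Carleman's criterion, $H$ is a.s. essentially self-adjoint on finitely supported vectors.

Write $G=(H-z)^{-1}$, and $H_\Lambda,G_\Lambda$ for the restriction to an interval and its resolvent. We use $\|\cdot\|,\|\cdot\|_1,\|\cdot\|_2$ for the operator, trace and Hilbert–Schmidt norms, $\mathsf s_j$ for the $j$-th largest singular value, and $A^\circ=(A^*)^{-1}$. Constants $C,c>0$ may change from line to line.

We assume the following throughout.

**(A)** $\mathbb E\|T_x^{\pm1}\|^c<\infty$ for some $c>0$.

**(B)** For each $d$ there are $C,c>0$ such that $\mathbb P(|q(T_x)|\le\varepsilon\|q\|)\le C\varepsilon^c$ for all $\varepsilon>0$ and all nonzero complex polynomials $q$ of degree at most $d$ in the real coordinates of $T_x$. Here $\|q\|$ is the largest modulus of a coefficient.

Shapiro [S] assumes $\mathbb K=\mathbb C$, second moments, supports with nonempty interior, and uniformly Hölder conditional laws for the real coordinates. These imply (B), by induction on the number of coordinates. Indeed, take $q$ real with $\|q\|=1$ and view it as a polynomial in the last coordinate $t$. Outside probability $C\varepsilon^c$, one of its coefficients exceeds $\sqrt\varepsilon$ in modulus. By Remez's inequality, $\{|t|\le R:|q|\le\varepsilon\}$ is then a union of at most $d$ intervals of length at most $CR\varepsilon^{1/(2d)}$. Take $R=\varepsilon^{-1/(4d)}$ and use (A). Rescaling the uniform law on a cube shows that (A) and a bounded density also imply (B).

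Put $g_m=-T_{2m}^\circ T_{2m-1}$. Its Lyapunov exponents $\xi_1>\dots>\xi_N$ are distinct (§3), and the zero-energy exponents of $H$ are $\pm\xi_j/2$. Call the model **critical** if $\xi_k=0$ for some $k$. Rescaling the odd hoppings by a positive factor therefore gives exactly $N$ critical points. At criticality,
$$(2m)^{-1/2}\log\mathsf s_k(g_m\cdots g_1)$$
converges to a centred Gaussian of variance $\sigma^2>0$ (Lemma 3). For $N=1$, $2\sigma^2=\operatorname{Var}\log|T_0|+\operatorname{Var}\log|T_1|$.

The fractional-moment condition at $E$ is that, for some $C,\mu>0$,
$$\sup_{\eta\ne0}\mathbb E\|G(x,y;E+i\eta)\|^s\le Ce^{-\mu|x-y|}\qquad(x,y\in\mathbb Z).\tag{FM}$$
When it holds, let $\mu_s(E)$ be the supremum of the admissible $\mu$.

### Previous results

- Shapiro's main theorem gives (FM) for $E\ne0$, and for $E=0$ in the noncritical case. It does not estimate the rate. The general strip theorem of Macera and Sodin [MaS] needs an on-site potential and does not cover $H$.
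- Index theory gives a qualitative breakdown of localization at topological phase boundaries [PS].
- For one channel, the Dyson singularity of the density of states is proved in [KV, DSS1]. The $1/|\log E|$ scaling of the Lyapunov exponent is proved in [DSS2].
- The best transport result I know is due to Marković and Schulz-Baldes [MS]. It concerns $N=1$ with i.i.d. hoppings in a compact subset of $(0,\infty)$. For each $\alpha>1/2$, it bounds the averaged $p$-th moment below by $c(\log t)^{(p-1)/\alpha}$, up to a small error. It applies in a box of length $n$, at times with $\log t\asymp n^\alpha$.

### New results

**Theorem 1.** There is $s_0\in(0,1)$ such that the following hold for $0<s\le s_0$.

(a) For each $z_0>0$, $\mathbb E\|G(x,y;z)\|^s\le Ce^{-c|x-y|}$ uniformly over nonreal $|z|\ge z_0$.

(b) (FM) holds at $E=0$ if and only if the model is noncritical. At criticality, for every $s\in(0,1)$ and small $\eta>0$,
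$$\max_{x=0,1}\mathbb E\|G(x,x;i\eta)\|^s\ge c\,\eta^{-s}/\log^2\eta.$$

(c) At criticality, for every $\varepsilon>0$ there are $C,z_0>0$ such that, for nonreal $|z|\le z_0$,
$$\mathbb E\|G(x,y;z)\|^s\le C|z|^{-s}\exp\Big(-(1-\varepsilon)\frac{\pi^2\sigma^2|x-y|}{2\log^2|z|}\Big).\tag{1}$$
The constant in the exponent is optimal:
$$\lim_{E\to0}\mu_s(E)\log^2|E|=\frac{\pi^2\sigma^2}{2}.$$

To state the consequences, let $P=1_{(-\infty,0)}(H)$ and $\mathsf h(u)=-u\log u-(1-u)\log(1-u)$. Define
$$\mathcal N(\eta)=\tfrac12\mathbb E\operatorname{tr}1_{\{0,1\}}1_{[-\eta,\eta]}(H),\qquad \mathcal T(f,r)=\sum_{|y|\ge r}\|f(H)(y,0)\|_2^2,$$
$$M_p(t)=\frac1t\int_0^t\mathbb E\sum_y|y|^p\|e^{-it'H}(y,0)\|_2^2\,dt',\qquad S_n=\operatorname{tr}\mathsf h(1_{[1,n]}P1_{[1,n]}).$$
Let $\tau>0$ be the random variable with $\mathbb Ee^{-\lambda\tau}=\sqrt{2\lambda}/\sinh\sqrt{2\lambda}$. Then $\mathbb E\tau=1/3$ and $\mathbb E\tau^2=7/45$.

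**Theorem 2.** At criticality, for every $N$:

(a) $\mathcal N(\eta)\sim\sigma^2/\log^2\eta$ as $\eta\downarrow0$.

(b) The spectrum is a.s. pure point, and
$$\mathbb E\sup_{|f|\le1}\mathcal T(f,r)\le\frac Cr,\qquad \mathbb E\sum_{|y|\ge r}\|P(y,0)\|_2^2\sim\frac1{12r}\quad(r\to\infty).$$

(c) For $0<p<1$, $\mathbb E\sup_t\sum_y|y|^p\|e^{-itH}(y,0)\|_2^2<\infty$. As $t\to\infty$,
$$M_1(t)\sim\tfrac13\log\log t,\qquad M_p(t)\sim\frac{\mathbb E\tau^p}{2p-2}\Big(\frac{\log t}{\sigma}\Big)^{2p-2}\quad(p>1).$$

(d) $\mathbb ES_n\sim\frac{\log2}{3}\log n$ as $n\to\infty$.

To my knowledge, Theorem 1(c) and the quantitative statements in Theorem 2(b)–(d) are new even for $N=1$. Theorem 2(a) is new for $N\ge2$. Condition (B) excludes atomic laws, which the one-channel papers above allow.

In the physics literature, the length $\log^2|E|$ was predicted in [BF], the inverse-square correlations in [F, HVLM], logarithmic transport in [BAK], and the entropy law in [RM]. The link between small eigenvalues and extrema of a random walk is used in [BoF, KV, MS].

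We also prove the noncritical statements, since our hypotheses are weaker than those of [S].

## 2. Green function estimates

Let $\mathbb E_{x,\dots,y}$ denote expectation over the listed hoppings only. By (B), a nonzero polynomial in finitely many hoppings is a.s. nonzero. Evaluating determinants at $T=0$ shows that the finite-volume inverses below exist a.s. for each $z\ne0$.

For nonreal $z$, moment bounds pass to infinite intervals by strong resolvent convergence and Fatou's lemma. We use $G(x,y;z)=G(y,x;\bar z)^*$ freely.

**Lemma 1.** There are $s_0,C>0$ such that, for finite $\Lambda$, $z\ne0$ and $0<s\le8s_0$, we have $\mathbb E\|T_x^{\pm1}\|^s\le C$ and
$$\mathbb E_x\|G_\Lambda(x,x-1)\|^s\le C,\qquad \mathbb E_{x,x+1,y,y+1}\|G_\Lambda(x,y)\|^s\le C|z|^{-s}.$$
In particular, $\mathbb E\|G_\Lambda\|^{s_0}\le C|\Lambda|^2|z|^{-s_0}$.

*Proof.* Drop the subscript $\Lambda$ and let $q(T_x)=\det(H-z)$. The entries of $G(x,x-1)$ and $G(x-1,x)$ are fixed linear combinations of first derivatives of $q$, divided by $q$. For $\mathbb K=\mathbb R$ this uses $G=G^{\mathsf T}$. These entries are thus at most $C(1+\|T_x\|)^{2N}\|q\|/|q(T_x)|$, and (A), (B) give the first bound. The identity
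$$zG(x,x)=T_{x+1}^*G(x+1,x)+T_xG(x-1,x)-1$$
gives the second bound for $x=y$. Both arguments allow an added imaginary potential at another site.

For $x\ne y$, take $\operatorname{Im}z\ge0$. Put $G^x=(H-z-i|z|1_x)^{-1}$ and $G^{xy}=(H-z-i|z|1_{\{x,y\}})^{-1}$. Taking imaginary parts gives $\|G^{xy}(x,y)\|\le1/|z|$. The resolvent identity gives
$$G(x,y)=(1-i|z|G(x,x))\,G^{xy}(x,y)\,(1-i|z|G^x(y,y)).$$
Hölder's inequality finishes the proof. ∎

The next lemma refines the decoupling argument of [S, §6].

**Lemma 2.** There are $C_0,C$ with the following property. Let $0<s'\le s\le s_0$ and $z\ne0$, let $n$ be even, and suppose
$$C_0\,\mathbb E\|G_{[1,n]}(1,n)\|^{s'}\le\beta\le1.$$
Then for $x\le y$ in any finite $\Lambda$,
$$\mathbb E\|G_\Lambda(x,y)\|^s\le C|z|^{-s}(1+|z|^{-3s'})\beta^{(y-x)/n-3}.$$

*Proof.* By Lemma 1 we may assume $y-x>3n$. Cut $\Lambda$ into $\Lambda',\Lambda''$ at a bond $(b,b+1)$ with $x\le b<y$, and put $T=T_{b+1}$. Then
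$$\begin{aligned}G_\Lambda(x,y)&=-G_\Lambda(x,b)T^*G_{\Lambda''}(b+1,y)=-G_{\Lambda'}(x,b)T^*G_\Lambda(b+1,y)\\&=-G_{\Lambda'}(x,b)\big[T^*-T^*G_\Lambda(b+1,b)T^*\big]G_{\Lambda''}(b+1,y).\end{aligned}\tag{2}$$
Under $\mathbb E_{b+1}$, the bracket has $s'$-th moment at most a constant $C_0$. The two outer factors and $T$ are independent.

Let $Y=\|G_{[x+1,y-1]}(x+1,y-1)\|$. Cutting at all multiples of $n$, and using Lemma 1 on the two end pieces, gives
$$\mathbb EY^{s'}\le C|z|^{-2s'}\beta^{(y-x)/n-3}.$$
Put $\mathbb E'=\mathbb E_{x,x+1,y,y+1}$. The first line of (2), used at $b=x$ and $b=y-1$, gives $\mathbb E'\|G_\Lambda(x,y)\|^{2s'}\le C|z|^{-4s'}Y^{2s'}$. Cauchy–Schwarz and Lemma 1 now give $\mathbb E'\|G_\Lambda(x,y)\|^s\le C|z|^{-s-s'}Y^{s'}$. ∎

### Transfer matrices

With $\Psi_x=(T_{x+1}^*\psi_{x+1},\psi_x)$, the equation $H\psi=z\psi$ at $x$ reads $\Psi_x=\mathsf S\,a(T_x)\Psi_{x-1}$, where
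$$\mathsf S=\begin{pmatrix}z&-1\\1&0\end{pmatrix},\qquad a(T)=\begin{pmatrix}T^\circ&0\\0&T\end{pmatrix}.$$
Let $\Phi_n$ map $\Psi_0$ to $\Psi_n$. For real $z$ it lies in the group $\mathsf G$ of matrices over $\mathbb K$ preserving the standard skew-Hermitian form. This group is $Sp_{2N}(\mathbb R)$ or a conjugate of $U(N,N)$, so $\mathsf s_{N+1}(\Phi_n)=1/\mathsf s_N(\Phi_n)$.

For any $z$, with $R=(1+\|T_1\|+\|T_1^{-1}\|)(1+\|G_{[1,n]}\|)$,
$$\|G_{[1,n]}(n,1)\|\le2R^2\,\mathsf s_{N+1}(\Phi_n).\tag{3}$$
To see this, parametrize solutions by $p=T_1\psi_0$ and $q=T_{n+1}^*\psi_{n+1}$. On $[1,n]$ we have $\psi=-G_{[1,n]}(\cdot,1)p-G_{[1,n]}(\cdot,n)q$. Put $\epsilon=\mathsf s_{N+1}(\Phi_n)$. We may assume $\epsilon R\le1/2$, since otherwise (3) is trivial. On an $N$-dimensional space of solutions,
$$|q|\le|\Psi_n|\le\epsilon|\Psi_0|\le\epsilon R(|p|+|q|).$$
There $|q|\le|p|$, so $p$ takes every value. Finally $|G_{[1,n]}(n,1)p|\le R|\Psi_n|\le2\epsilon R^2|p|$.

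We use the following theorem of Guivarc'h–Raugi and Goldsheid–Margulis; see [BQ1, Ch. 10].

> **(Z)** A Zariski-dense probability measure with finite logarithmic moment on a Zariski-connected real reductive group has a unique stationary measure on the flag variety. Its Lyapunov vector lies in the open Weyl chamber.

For $GL_N(\mathbb K)$ this means that the exponents are distinct. For $\mathsf G$ it implies that none vanishes.

**Proof of Theorem 1(a).** We first show that $G_{[1,n]}(1,n;z)\to0$ in probability along even $n$, for each $z\neq0$.

Let $z$ be real. By (B), the Zariski closure of the semigroup generated by the support of $\Phi_2$ contains every $\mathsf Sa(X)\mathsf Sa(Y)$. It is a group, so it contains every $a(X)$ and $\mathsf S^{\pm1}a(X)\mathsf S^{\mp1}$.

Conjugating $\operatorname{diag}(1,-1)$ by $\mathsf S^{\pm1}$ and using $z\ne0$, we find that its Lie algebra contains $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Their conjugates by $a(X)$ span all Hermitian off-diagonal blocks. So the closure is $\mathsf G$. By (Z), $\mathsf s_{N+1}(\Phi_n)$ decays exponentially. Now apply (3) and Lemma 1.

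For nonreal $z$, use square-summability of $G_{[1,\infty)}(1,\cdot)$ and
$$G_{[1,n]}(1,n)=G_{[1,\infty)}(1,n)+G_{[1,\infty)}(1,n+1)T_{n+1}G_{[1,n]}(n,n).$$

Lemma 1 gives uniform integrability. Thus $\mathbb E\|G_{[1,n]}(1,n;z)\|^s$ tends to zero and is continuous in $z\ne0$. Lemma 2 applies with $\beta=1/2$ near each $z\neq0$. For all large $|z|$ it applies with $n=2$. Compactness proves (a), and also its finite-volume version including real $z$. ∎

## 3. The zero-energy cocycle

By (B), the law of $g_m$ is Zariski dense in $GL_N(\mathbb K)$, so (Z) applies. (In particular, the degeneracy asserted for Ginibre hopping in [S, §8] does not occur.)

Let $F_m=g_mF_{m-1}$ be the stationary Markov chain of full flags. Let $\omega_j(F)$ be a unit vector spanning the top exterior power of the $j$-dimensional member of $F$. Define $V^j_m$ and $d^j_m=e^{V^j_m-V^j_{m-1}}$ by
$$V_0^j=0,\qquad d_m^1\cdots d_m^j=|(\wedge^jg_m)\omega_j(F_{m-1})|.$$
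At criticality write $V=V^k$.

**Lemma 3.** The following hold uniformly in the initial flag $F_0$.

(i) $V^j_m-m\xi_j$ is within $C$ of a martingale whose increments have a bounded conditional exponential moment. Hence $\mathbb Ee^{\lambda(V^j_m-m\xi_j)}\le Ce^{C\lambda^2m}$ for small $|\lambda|$.

(ii) At criticality, $V$ obeys the functional central limit theorem with variance $2\sigma^2>0$ per step.

*Proof.* We use the centring method of [BQ2]. Abbreviate $\wedge^jg_1$ to $g$. Let $\varphi$ be a unit functional and $\omega$ a unit decomposable vector. Then $\varphi(g\omega)$ is a polynomial in $T_1$ of norm at least $c\|T_2\|^{-j}$, as one sees by maximizing over unitary $T_1$. Hence
$$\mathbb E|\varphi(g\omega)|^{-c}\le C.\tag{4}$$

Now give $\varphi$ a law stationary under $\varphi\mapsto\varphi g/|\varphi g|$, independently of $g$. By (4), $\mathbb E|\varphi(\omega)|^{-c}\le C$ for a smaller $c$. So $w(\omega)=\mathbb E\log|\varphi(\omega)|$ is bounded and continuous. Computing $\mathbb E\log|\varphi(g\omega)|$ in two ways gives
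$$\mathbb E\big[\log|g\omega|+w(g\omega/|g\omega|)\big]-w(\omega)=\mathbb E\log|\varphi g|.$$
The right side does not depend on $\omega$. By the law of large numbers for the resulting martingales, it equals $\xi_1+\dots+\xi_j$. Taking differences in $j$ proves (i).

The conditional variance of the martingale for $V$ is a continuous function of $F_m$. The chain is Feller on a compact space and has a unique stationary law. The time averages of this variance therefore converge in probability to a constant $2\sigma^2$, uniformly in $F_0$. The martingale invariance principle applies. By (4), $\log\|\wedge^j(g_m\cdots g_1)\|-\sum_{i\le j}V_m^i$ is tight, so $\sigma$ agrees with its definition in §1.

Suppose $\sigma=0$. Then $|V_m|\le C$ a.s. in the stationary chain. By continuity, this holds when all $g_i$ equal any one matrix $A$ in the support and $F_0$ is in the stationary support. By (4), the stationary law of $\omega_j(F_0)$ charges no proper subspace. For a typical $F_0$, therefore, $V_m/m$ tends to the logarithm of the $k$-th eigenvalue modulus of $A$. That modulus must be $1$. Thus $\det(1-g_1\otimes\bar g_1)=0$ a.s., contradicting (B). ∎

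### Diagonalization

Fix $\epsilon_0\in(0,1]$ such that distinct elements of $\{0,\xi_1,\dots,\xi_N\}$ differ by at least $3\epsilon_0$. For $\kappa\ge2$, call $[m_-,m_+]$ **$\kappa$-good** if $\|T_x^{\pm1}\|\le\kappa$ for $2m_-<x\le2m_+$ and
$$|V^j_m-V^j_{m'}-(m-m')\xi_j|\le\log\kappa+\epsilon_0|m-m'|$$
for all $j$ and all $m,m'$ in the interval. By (A), Lemma 3(i) and a union bound,
$$\mathbb P(\text{not }\kappa\text{-good}\mid F_{m_-})\le C(m_+-m_-)\kappa^{-c}.\tag{5}$$

On a good interval there are matrices $W_m$ with
$$g_mW_{m-1}=W_md_m,\qquad d_m=\operatorname{diag}(d_m^j),\qquad\|W_m^{\pm1}\|\le\kappa^C.\tag{6}$$
To construct them, choose unitary frames $U_m$ adapted to $F_m$, so that $R_m=U_m^*g_mU_{m-1}$ is upper triangular with diagonal $d_m$. Put $W_m=U_mY_m$, where $Y_{m_+}=1$ and $Y_{m-1}=R_m^{-1}Y_md_m$. Each $Y_m$ is unipotent, and for $i<j$,
$$(Y_{m-1})_{ij}=\frac{d^j_m}{d^i_m}(Y_m)_{ij}+\sum_{i<l\le j}(R_m^{-1})_{il}(Y_m)_{lj}d^j_m.\tag{7}$$
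A product of $n$ consecutive ratios $d^j_m/d^i_m$ is at most $\kappa^2e^{-\epsilon_0n}$. Induction on $j-i$ proves (6).

Define a site-diagonal operator by $\mathcal W_{2m}=W_m$ and $\mathcal W_{2m-1}=(T_{2m}^*W_m)^\circ$. On the corresponding sites, $\mathcal W^*H\mathcal W=\bigoplus_jH^j$, where
$$(H^ju)_{2m-1}=u_{2m}-d^j_mu_{2m-2},\qquad(H^ju)_{2m}=u_{2m-1}-d^j_{m+1}u_{2m+1}.\tag{8}$$
On each sublattice, $e^{\Theta^j}$ solves $H^ju=0$, where $\Theta^j_x=(-1)^xV^j_{\lceil x/2\rceil}$. Write $\tilde\psi=\mathcal W^{-1}\psi$. For $x,y$ of equal parity, summing (8) gives
$$\big|\tilde\psi^j_x-e^{\Theta^j_x-\Theta^j_y}\tilde\psi^j_y\big|\le\kappa^C\max_w|(H\psi)_w|\sum_{x'}e^{\Theta^j_x-\Theta^j_{x'}}.\tag{9}$$
Here $w$ lies strictly between $x$ and $y$, and $x'$ runs from $x$ to $y$ in steps of two.

If $[0,\ell]$ is good and $|z|\le1$, then (6) also gives
$$\Phi_{2\ell}=\hat W_\ell(\hat d_\ell+\mathcal E_\ell)\cdots(\hat d_1+\mathcal E_1)\hat W_0^{-1},\qquad\|\mathcal E_m\|\le\kappa^C|z|,\tag{10}$$
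where $\hat W_m=W_m^\circ\oplus W_m$ and $\hat d_m=d_m^{-1}\oplus d_m$. Let $\hat d(m,i)$ be the propagator of $\hat d$ from $i$ to $m$.

**Lemma 4.** In (10), let $|\rho|\le1$, $0<\delta\le1$ and $M\ge1$. Suppose that, for all $0\le i\le m\le\ell$, a fixed set of $r$ diagonal entries of $e^{-\rho(m-i)}\hat d(m,i)$ are at most $Me^{-\delta(m-i)}$, and the others are at least $M^{-1}e^{\delta(m-i)}$. There is $C$ such that $\kappa^CM|z|\le\delta$ implies
$$\mathsf s_{2N+1-r}(\Phi_{2\ell})\le\kappa^CMe^{\rho\ell}.$$

*Proof.* Let $\mathsf p$ project onto those $r$ coordinates, and let $v\in\operatorname{Ran}\mathsf p$. The equation
$$y_m=\hat d(m,0)v+\sum_{1\le i\le m}\hat d(m,i)\mathsf p\,\mathcal E_iy_{i-1}-\sum_{m<i\le\ell}\hat d(m,i)(1-\mathsf p)\mathcal E_iy_{i-1}$$
is a $\frac12$-contraction in the norm $\max_me^{-\rho m}|y_m|$. Its solution satisfies $y_m=(\hat d_m+\mathcal E_m)y_{m-1}$, $\mathsf py_0=v$ and $|y_\ell|\le2Me^{\rho\ell}|y_0|$. Apply the min–max principle. ∎

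**Proof of Theorem 1(b), noncritical case.** By (a), it suffices to consider $z=i\eta$ with $\Gamma=\log(1/|\eta|)$ large.

Take $\ell=\lceil5\Gamma/\epsilon_0\rceil$ and $\kappa=e^{c_1\Gamma}$ with $c_1$ small. On the good event, apply Lemma 4 with $r=N$, $\delta=-\rho=\epsilon_0$ and $M=\kappa$. By (3), $\|G_{[1,2\ell]}(1,2\ell)\|\le e^{-\Gamma}$. On the complement, which has probability at most $e^{-c\Gamma}$, this norm is at most $e^\Gamma$. Lemma 2 applies with a small fixed $s'$ and $\beta=e^{-c\Gamma}$, giving
$$\mathbb E\|G(x,y;i\eta)\|^s\le e^{C\Gamma-c|x-y|}.\tag{11}$$

For a second bound, solve (7) by series starting at $+\infty$. By Lemma 3(i), products of the ratios in (7) have exponentially decaying small moments. Induction and Hölder's inequality give frames on all of $\mathbb Z$ with $\sup_m\mathbb E\|W_m^{\pm1}\|^c<\infty$.

Since $\xi_j\ne0$, the equation $H^ju=\delta_y$ has a decaying solution. It is a multiple of $e^{\Theta^j}$ on the sublattice opposite to $y$, restricted to the side of $y$ where that function decays. Conjugating back gives a kernel $G_0$ with $HG_0=1$.

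Both $G_0$ and $G_0^2$ have exponentially decaying small moments. In particular their columns lie a.s. in the domain of $H$. Columnwise,
$$G=G_0+zG_0^2+z^2GG_0^2.$$
After decreasing $s_0$, this gives $\mathbb E\|G(x,y;i\eta)\|^s\le Ce^{-c|x-y|}+Ce^{-s\Gamma}$. Use this bound when $|x-y|$ is below a large multiple of $\Gamma$, and (11) otherwise. ∎

## 4. The sharp rate

From now on the model is critical. For a scale $\Gamma\ge1$, put
$$L=\Gamma^2/\sigma^2,\qquad\kappa=e^{\sqrt\Gamma}.$$
Thus $\kappa^C$ and all powers of $\Gamma$ are $e^{o(\Gamma)}$.

**Lemma 5.** Let $\Lambda\subset\Lambda'\subset\mathbb Z$ be intervals with $|\Lambda|\le K\Gamma^2$. Let $\Pi=1(|H_{\Lambda'}|\le e^{-\Gamma})$. Then $\mathbb E\|1_\Lambda\Pi\|_1^4\le C_K$.

*Proof.* The norm is at most $N|\Lambda|$. By (5), we may assume that $\Gamma$ is large and that an interval of cells covering $\Lambda$ is good.

Split $\Lambda$ greedily into $q$ intervals on which $V_{\lceil x/2\rceil}$ oscillates by at most $\Gamma/2$. Let $\psi\in\operatorname{Ran}\Pi$ be a unit vector vanishing at the first two and last two sites of each piece.

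Apply (9) with $y$ one of these sites. For $j\ne k$, choose the side towards which $\Theta^j$ drifts upward. We obtain $\|1_\Lambda\psi\|\le e^{-\Gamma/2+o(\Gamma)}$. By min–max,
$$\|1_\Lambda\Pi\|_1\le4Nq+N|\Lambda|e^{-\Gamma/3}.$$
By Lemma 3(i) and Doob's inequality, each greedy piece has conditional probability at least $1/2$ of lasting $c\Gamma^2$ sites or reaching the end of $\Lambda$. So $q$ has bounded moments. ∎

**Coupling.** It suffices to prove limits along a subsequence of any given sequence $\Gamma\to\infty$. By Lemma 3, stationarity and Skorokhod's representation, we may couple copies of the model so that
$$\Gamma^{-1}V_{\lceil tL/2\rceil}\to B(t)\quad\text{locally uniformly, a.s.},\tag{12}$$
where $B$ is a standard two-sided Brownian motion. Along a further subsequence, any prescribed events of probability tending to one hold eventually. In particular, $[-\Gamma^3,\Gamma^3]$ is eventually good.

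### Upper bound on the Green function

Let $\Gamma=\log(1/|z|)\to\infty$, with real $z$ allowed. Fix $K$, and put $\ell=\lceil KL/2\rceil$ and $n=2\ell$. Let $A(z)$ be the upper left $N\times N$ block of $\Phi_n$. Considering solutions with $\psi_0=0$ gives $G_{[1,n]}(1,n)=-T_1^\circ A(z)^{-1}$. Hence
$$\|G_{[1,n]}(1,n)\|\le\kappa\,\|\wedge^{N-1}\Phi_n\|/|\det A(z)|.\tag{13}$$

*The numerator.* Put $\Sigma_m=\sum_{j<k}V^j_m-\sum_{j>k}V^j_m$. Exactly $N-1$ modes of $\hat d$ have positive drift. Goodness gives $\|\wedge^{N-1}\hat d(m,i)\|\le\kappa^Ce^{\Sigma_m-\Sigma_i}$ for $m\ge i$. Expanding the exterior power of (10) in its error terms yields
$$\|\wedge^{N-1}\Phi_n\|\le\kappa^Ce^{\Sigma_\ell}(1+\kappa^C|z|)^\ell=e^{\Sigma_\ell+o(\Gamma)}.\tag{14}$$

*The denominator.* Let $D$ be the block of $H_{[1,n]}$ mapping even sites to odd sites, with singular values $\lambda_i$. The eigenvalues of $H_{[1,n]}$ are $\pm\lambda_i$. They are the zeros of the degree-$Nn$ polynomial $\det A(z)$, with multiplicity. Since $A(0)=g_\ell^\circ\cdots g_1^\circ$,
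$$|\det A(z)|=e^{-\sum_jV^j_\ell}\prod_i|1-z^2/\lambda_i^2|.$$

By Lemmas 1 and 5, we may assume that all $|z\pm\lambda_i|\ge|z|/\kappa$, and that at most $\Gamma^{1/4}$ of the $\lambda_i$ are below $|z|^{1/2}$. The ratio
$$|\lambda_i^2-z^2|/\max(\lambda_i,|z|)^2$$
is at least $(2\kappa)^{-2}$ for those indices, and at least $1-|z|$ for the others. Thus, for each $r$,
$$\prod_i|1-z^2/\lambda_i^2|\ge e^{-o(\Gamma)}\prod_i\max(1,|z|/\lambda_i)^2\ge e^{-o(\Gamma)}|z|^{2r}\|\wedge^rD^{-1}\|^2.$$

By (8), $D^{-1}$ is the direct sum of the triangular matrices
$$\big(e^{V^j_m-V^j_{m'}}1_{m\ge m'}\big)_{1\le m,m'\le\ell},$$
up to left and right factors whose norms and inverse norms are at most $\kappa^C$.

Take $m_1'\le m_1<\dots<m_p'\le m_p$ and $r=p+k-1$. Consider the minor using row $\ell$ and column $1$ in each channel $j<k$, and rows $m_i$ and columns $m'_i$ in channel $k$. It is triangular, so for fixed $p$,
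$$\log\|\wedge^rD^{-1}\|\ge\sum_{j<k}V^j_\ell+\sum_{i=1}^p(V_{m_i}-V_{m_i'})-o(\Gamma).$$
Insert this and (14) in (13). All noncritical channels cancel. Almost surely, for all $0\le t_1'<t_1<\dots<t_p'<t_p\le K$,
$$\limsup\frac{\log\|G_{[1,n]}(1,n)\|}{\Gamma}\le2(k-1)+B(K)-2\sum_i\big(B(t_i)-B(t_i')-1\big).\tag{15}$$

*The Brownian estimate.* The optimal sum in (15) is a truncated variation (cf. [LM]), which we bound by reflection. Let $X=B+Q^--Q^+$ be $B$ reflected in $[-\frac12,\frac12]$, where $Q^\pm$ increases only when $X=\pm\frac12$. Put $Q=Q^++Q^-$.

Group the visits of $X$ to $\frac12$ before time $K$ into runs separated by visits to $-\frac12$. Let $t_i$ be the last visit in run $i$. Let $t_i'$ be the last preceding visit to $-\frac12$, or $0$ if there is none. Then
$$\sum_i(B(t_i)-B(t_i')-1)\ge Q^+_K-\tfrac12,\qquad B(K)\le\tfrac12+Q_K^+-Q_K^-.$$
So the right side of (15) is at most $2N-Q_K$.

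For $0<\alpha<\pi$, put $\theta=\alpha\tan(\alpha/2)$. By Itô's formula, $e^{\alpha^2t/2-\theta Q_t}\cos(\alpha X_t)$ is a martingale. Lemma 1 makes $\|G_{[1,n]}(1,n)\|^{\theta/\Gamma}$ uniformly integrable. Therefore
$$\limsup_{z\to0}\mathbb E\|G_{[1,n]}(1,n)\|^{\theta/\Gamma}\le\frac{e^{2N\theta}}{\cos(\alpha/2)}e^{-\alpha^2K/2}.$$
Choose $\alpha$ close to $\pi$, then $K$ large. For small $z$, Lemma 2 applies with $s'=\theta/\Gamma$ and $\beta=e^{-(1-\varepsilon/2)\pi^2K/2}$. This proves (1).

The proof gives (1) in finite volume too, including real $z$, uniformly for $\theta/\Gamma\le s\le s_0$. With part (a) and $|E+i\eta|\ge|E|$, we obtain $\liminf_{E\to0}\mu_s(E)\log^2|E|\ge\pi^2\sigma^2/2$.

### Optimality

Suppose (FM) holds at $E\ne0$ with rate $\mu$. We claim that
$$\mathbb E\,\mathsf s_N(\Phi_n(E))^{-s}\le Ce^{-\mu n}.\tag{16}$$
Let $z=E+i\eta$ and $\psi=G(\cdot,0)v$. The equation at site $0$ gives
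$$v=T_1^*\psi_1-\big(z+T_0G_{(-\infty,-1]}(-1,-1)T_0^*\big)\psi_0.$$
Thus $|v|\le Y|\Psi_0|$, where $Y$ depends only on $(T_x)_{x\le0}$ and is tight uniformly in $0<\eta\le1$.

The vectors $\Psi_0$ fill an $N$-dimensional space. By min–max,
$$\mathsf s_{N+1}(\Phi_n(z))\le Y(1+\|T_{n+1}\|)\big(\|G(n,0)\|+\|G(n+1,0)\|\big).$$
The prefactor is independent of $\Phi_n$, and is bounded by a constant with probability at least $1/2$. Take $s$-th moments on that event and let $\eta\downarrow0$. Fatou's lemma gives (16).

Now let $\Gamma=\log(1/|E|)$. Fix a small $\varepsilon>0$ and $K\ge1$, and put $a=\frac12-2\varepsilon$. Brownian motion stays in $(-a,a)$ until time $K$ and ends in $(0,\varepsilon)$ with probability
$$p_K\ge c_\varepsilon e^{-\pi^2K/(8a^2)}.$$
Consider $q$ successive blocks of $\ell=\lceil KL/2\rceil$ cells. On each block require that:

- the increment path of $V/\Gamma$ stays in $(-a,a)$;
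- it ends in $\pm(0,\varepsilon)$, with sign opposite to that of $V$ at the start of the block;
- the block is good with $(\kappa,\epsilon_0)$ replaced by $(\sqrt\kappa,\epsilon_0/2)$.

For large $\Gamma$, Lemma 3(ii) and (5) give each block conditional probability at least $p_K/2$. On the intersection of these events, $[0,q\ell]$ is $\kappa$-good, because $\log\kappa\le\epsilon_0\ell$. Also $|V_m|\le(\frac12-\varepsilon)\Gamma$ throughout.

Apply Lemma 4 with $r=N+1$, $\rho=\delta=\Gamma^{-3}$ and $M=e^{(1-2\varepsilon)\Gamma}$. For every $q$,
$$\mathbb P\big(\mathsf s_N(\Phi_{2q\ell}(E))\le C_Ee^{q\ell/\Gamma^3}\big)\ge(p_K/2)^q.$$
Comparison with (16) gives $\mu_s(E)\le(2\ell)^{-1}\log(2/p_K)+\Gamma^{-3}$. Multiply by $\Gamma^2$. Let $E\to0$, then $K\to\infty$, then $\varepsilon\to0$. This completes Theorem 1(c). ∎

## 5. Dynamical localization on each energy scale

Let $I_1=\{|E|>e^{-2}\}$, and let $I_\Gamma=\{e^{-2\Gamma}<|E|\le e^{-\Gamma}\}$ for $\Gamma=2,4,8,\dots$. At scale $\Gamma$, put $\Delta_i=(i\Gamma^2,(i+1)\Gamma^2]$.

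**Lemma 6.** With suprema over Borel functions $|f|\le1_{I_\Gamma}$, let
$$Z_{ij}=\sup_f\|1_{\Delta_i}f(H)1_{\Delta_j}\|_1^2+\sum_{x\in\Delta_j}\sup_f\|1_{\Delta_i}f(H)1_x\|_2^2.$$
Then $\mathbb EZ_{ij}\le Ce^{-c|i-j|}$, uniformly in $\Gamma$.

*Proof.* Lemma 5 gives $\mathbb EZ_{ij}^2\le C$; for $\Gamma=1$ this is trivial. We may assume $K=\lfloor(|i-j|-1)/2\rfloor\ge1$. It suffices to show $Z_{ij}\le Ce^{-cK}$ outside probability $Ce^{-cK}$.

*Fixed energy.* Let $\Lambda=[a,b]=\bigcup_{|l-i|\le K}\Delta_l$ and $X(E)=1_{\Delta_i}G_\Lambda(E)1_{\{a,b\}}$. The finite-volume forms of Theorem 1(a) and (1), with Jensen's inequality, give $s_1\in(0,s_0]$ such that
$$\mathbb E\|G_{[x,y]}(x,y;E)\|^{s_1/\Gamma}\le Ce^{-c(y-x)/\Gamma^2}\qquad(E\in\bar I_\Gamma).$$
Lemma 1 gives $\mathbb E\|G_\Lambda(E)\|^{s_1/\Gamma}\le CK^2$. Apply the first line of (2) at the ends of $\Delta_i$. By Hölder's inequality, $\mathbb E\|X(E)\|_2^{s_1/(3\Gamma)}\le Ce^{-cK}$. Thus, for $\delta=e^{-c_1K\Gamma}$ with $c_1$ small,
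$$\mathbb P(\|X(E)\|_2\ge\delta)\le Ce^{-cK}.\tag{17}$$

*All energies.* We use the endpoint argument of [MaS]. To avoid losing powers of $\Gamma$, we first reduce the degree of $X$.

For $\Gamma\ge2$, keep the poles of $X$ in $[-e^{-\Gamma/2},e^{-\Gamma/2}]$. The number $\nu$ of eigenvalues of $H_\Lambda$ there has mean at most $CK$, by Lemma 5. Replace the rest of $X$ by its Taylor polynomial at $0$ of degree $d$. On $\bar I_\Gamma$ the error is at most $Ce^{-d\Gamma/2}$, which is below $\delta$ for some $d\le CK$. Call the result $\tilde X$. For $\Gamma=1$, take $\tilde X=X$ and $\nu=N|\Lambda|$.

Let $\mathcal R_i$ consist of those $E\in\bar I_\Gamma$ that are eigenvalues of $H_\Lambda$ or satisfy $\|\tilde X(E)\|_2\ge2\delta$. Since $\tilde X$ is rational, $\mathcal R_i$ is a union of at most $C(\nu+K)$ compact intervals. By (17), it contains any fixed energy with probability at most $Ce^{-cK}$.

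The analogous set $\mathcal R_j$ is independent of $\mathcal R_i$. If they meet, one contains an endpoint of the other. This has probability at most $CKe^{-cK}$. So assume they are disjoint. By (A), we may also assume that the hoppings leaving the two boxes have norm at most $\delta^{-1/2}$.

*Conclusion.* Represent $H$ as multiplication by a function $E(\cdot)$ on an $L^2$ space. The conjugated images of the basis vectors form, almost everywhere, a solution $\psi$ of $H\psi=E\psi$. For finite $\Delta$ and Borel $J$,
$$\|1_\Delta1_J(H)\|_2^2=\int_{E\in J}\|1_\Delta\psi\|^2.$$
For $E\in I_\Gamma\setminus\mathcal R_i$, solving the equation in $\Lambda$ gives $\|1_{\Delta_i}\psi\|\le3\sqrt\delta\,\|1_{\{a-1,b+1\}}\psi\|$. Integration yields
$$\|1_{\Delta_i}1_{I_\Gamma\setminus\mathcal R_i}(H)\|_2\le C\sqrt\delta,$$
and likewise for $j$. The two energy sets cover $I_\Gamma$. Hence $\|1_{\Delta_i}f(H)1_{\Delta_j}\|_2\le C\sqrt\delta$ for all $f$, and $Z_{ij}\le C\Gamma^2\delta\le Ce^{-cK}$. ∎

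Lemma 5 on arbitrarily long intervals, with stationarity, shows that $\ker H=\{0\}$ a.s. Averaging Lemma 6 over the even sites of a block gives
$$\Big(\mathbb E\sup_{|f|\le1_{I_\Gamma}}\mathcal T(f,r)\Big)^{1/2}\le C\Gamma^{-1}e^{-cr/\Gamma^2}.\tag{18}$$
The sum over dyadic $\Gamma$ is at most $Cr^{-1/2}$. Minkowski's inequality proves the upper bound in Theorem 2(b), and hence the case $p<1$ of Theorem 2(c). The same bound holds from every starting site, so the RAGE theorem gives pure point spectrum.

## 6. Low-energy states pair Brownian extrema

The *depth* $h(a)$ of a local maximum $a$ of $B$ is the largest $h$ such that, on each side of $a$, the path falls by $h$ before exceeding $B(a)$. Define it symmetrically for minima.

Extrema of depth at least $h$ are called $h$-extrema. They are locally finite and alternate between maxima and minima. The piece between consecutive ones is an $h$-slope. It has height at least $h$, stays between its end values, and contains no move of size $h$ against its direction.

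We use the following result of Neveu and Pitman [NP].

> The $h$-extrema form a stationary renewal process of intensity $h^{-2}$. Under its Palm law the slopes are i.i.d. up to sign. Their heights are $h+\zeta$, with $\zeta$ exponential of mean $h$. Given $\zeta$, the length has Laplace transform $\frac{w}{\sinh w}\exp(-\frac\zeta h(w\coth w-1))$, where $w=h\sqrt{2\lambda}$.

Almost surely, the local extreme values are distinct, and so are the differences between maximum and minimum values. An extremum of depth exactly $h$ ends an $h$-slope of height exactly $h$. The other end then also has depth $h$. Thus extrema form maximum–minimum pairs $\{a,a^*\}$, and different pairs have different depths.

Per unit length, pairs with depth in $dh$ and $|a-a^*|\in dl$ have intensity
$$h^{-3}\,dh\;\mathbb P(h^2\tau\in dl).\tag{19}$$
To see this, call an $h$-slope short if its height is below $h+\delta$. A short slope with no short neighbour is a pair of depth in $[h,h+\delta)$. Conversely, every extremum of such depth ends a short slope. Short slopes have intensity $h^{-3}\delta+O(\delta^2)$, and adjacent short slopes have intensity $O(\delta^2)$. At $\zeta=0$ the length has the law of $h^2\tau$. Letting $\delta\to0$ proves (19).

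Work in the coupling (12). For an extremum $a$, choose a compact neighbourhood $U$ on which $a$ is the unique maximizer or minimizer. Define a unit vector $\phi_a$ by requiring $\mathcal W^{-1}\phi_a$ to lie in channel $k$ and to be a positive multiple of $e^{\Theta^k}$ on the following sites, and zero elsewhere:

- the even sites of $LU$, if $a$ is a maximum;
- the odd sites of $LU$, if $a$ is a minimum.

Write $\approx$ for a difference that is a.s. eventually at most $e^{-c\Gamma}$, with a random $c>0$. By (6) and (12), changing $U$ changes $\phi_a$ by $\approx0$. Thus $\phi_a$ concentrates at $La$, and distinct $\phi_a$ are orthogonal up to $\approx$.

Put $\Lambda_K=[-KL,KL]$ and $\Pi_h=1(|H|\le e^{-h\Gamma})$.

**Lemma 7.** For fixed $h,K>0$, in trace norm,
$$1_{\Lambda_K}\Pi_h\approx\Pi':=\sum_{|a|<K,\ h(a)>h}\phi_a\phi_a^*.$$

*Proof.* The ranks are $O(\Gamma^2)$, so it suffices to use operator norm. Almost surely, every $h$-slope has height strictly above $h$ and $\pm K$ are not extrema.

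For an $h$-extremum $a$, take $U$ to be its two adjacent slopes. By (8), $H\phi_a$ is supported at the ends of $LU$, so $\|H\phi_a\|\le e^{-(h+c)\Gamma}$. Hence $\Pi_h\phi_a\approx\phi_a$ and $\Pi'\Pi_h\approx\Pi'$.

Conversely, let $\psi\in\operatorname{Ran}\Pi_h$ be a unit vector and $x\in\Lambda_K$. For $j\ne k$, apply (9) with $y$ at distance about $\Gamma^2$, on the side where $\Theta^j$ drifts upward. This gives $\tilde\psi^j_x\approx0$.

For $j=k$ and even $x$, let $a$ be the upper end of the slope containing $x/L$. Apply (9) with $y$ the even site nearest $La$. Moves against each of the finitely many relevant slopes have size at most $h-c$. So the right side of (9) is $\approx0$. For odd $x$, use the lower end.

Thus $1_{\Lambda_K}\psi$ is exponentially close to the span of the vectors in $\Pi'$, uniformly in $\psi$. This gives $(1_{\Lambda_K}-\Pi')\Pi_h\approx0$, and the lemma follows. ∎

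Applying the lemma at rational $h$ shows that the spectral measure of $\phi_a$ concentrates on
$$|E|=e^{-(h(a)+o(1))\Gamma}.\tag{20}$$

Fix $0<h_0<h_1$ and let $J=\{e^{-h_1\Gamma}<|E|\le e^{-h_0\Gamma}\}$. Let $\mathcal A_K$ be the set of extrema in $(-K,K)$ with depth in $(h_0,h_1)$. Write $f_{\rm odd}(E)=(f(E)-f(-E))/2$.

**Lemma 8.** In probability, uniformly over $|f|\le1_J$,
$$\Big\|f(H)1_{\Lambda_K}-\sum_{a\in\mathcal A_K}(\alpha_a\phi_a+\beta_a\phi_{a^*})\phi_a^*\Big\|_1\to0,$$
for coefficients satisfying $|\alpha_a|\le1$ and $|\beta_a|=\|f_{\rm odd}(H)\phi_a\|$.

*Proof.* Lemma 7 gives $f(H)1_{\Lambda_K}\approx\sum_{a\in\mathcal A_K}f(H)\phi_a\phi_a^*$.

Fix $K'>K$. Choose rationals $h'<h(a)<h''$ so that no extremum in $[-K',K']$ other than $a,a^*$ has depth between them. Then
$$1_{\Lambda_{K'}}f(H)\phi_a\approx1_{\Lambda_{K'}}(\Pi_{h'}-\Pi_{h''})f(H)\phi_a.$$
By Lemma 7, this is exponentially close to $\operatorname{span}(\phi_a,\phi_{a^*})$.

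The set $J$ meets boundedly many dyadic windows, all at scales comparable to $\Gamma$. Lemma 6 therefore gives
$$\mathbb E\sup_f\|(1-1_{\Lambda_{K'}})f(H)1_{\Lambda_K}\|_1\le Ce^{-c(K'-K)}.$$
Let $\Gamma\to\infty$ and then $K'\to\infty$. The distance from $f(H)\phi_a$ to that span tends to zero in probability, uniformly in $f$. Finally, odd functions of $H$ exchange the sublattices and even functions preserve them. This identifies $|\beta_a|$. ∎

## 7. Completion of the proofs

### Density of states and failure of (FM)

By Lemma 7, $\operatorname{tr}1_{\Lambda_1}\Pi_1$ converges to the number of $1$-extrema in $(-1,1)$, whose mean is $2$. Lemma 5 gives uniform integrability. Hence $L\,\mathcal N(e^{-\Gamma})\to1$, which is Theorem 2(a).

For at least one $x\in\{0,1\}$, we have $\mathbb E\operatorname{tr}\operatorname{Im}G(x,x;i\eta)\ge\mathcal N(\eta)/(2\eta)$. Since $\|G\|\le1/\eta$, also $\|G(x,x)\|^s\ge\eta^{1-s}\|G(x,x)\|$. These two bounds complete Theorem 1(b).

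### Fermi projection

Take $\Gamma=\sigma\sqrt r$, so that $L=r$. Consider
$$\sum_{x\in\Lambda_1\text{ even}}\ \sum_{|y-x|\ge r}\|f(H)(y,x)\|_2^2.$$
Its mean is $(r+O(1))\mathbb E\mathcal T(f,r)$. Lemma 8, concentration of the $\phi_a$, and uniform integrability from Lemma 5 give
$$r\,\mathbb E\mathcal T(f,r)=\mathbb E\sum_{\substack{a\in\mathcal A_1\text{ a maximum}\\|a-a^*|>1}}\|f_{\rm odd}(H)\phi_a\|^2+o(1),\tag{21}$$
uniformly over $|f|\le1_J$.

By (18), energies outside $J$ contribute to $(r\mathbb E\mathcal T)^{1/2}$ an amount tending to zero as $h_0\to0$ and $h_1\to\infty$, uniformly in large $r$. So we may remove the cutoff after taking limits in (21).

For $f=1_{(-\infty,0)}$ we have $|f_{\rm odd}|^2=1/4$ away from zero. The window $(-1,1)$ has length $2$, so (19) gives the limit
$$2\cdot\frac14\int_0^\infty h^{-3}\,\mathbb P(h^2\tau>1)\,dh=\frac{\mathbb E\tau}4=\frac1{12}.$$
This completes Theorem 2(b).

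### Transport

Let $\bar{\mathcal T}_t(r)$ be the average of $\mathbb E\mathcal T(e^{-it'\cdot},r)$ over $t'\in[0,t]$. Then
$$M_p(t)=\int_0^\infty pr^{p-1}\bar{\mathcal T}_t(r)\,dr.$$
Suppose $r,t\to\infty$ with $r\sigma^2/\log^2t\to u\in[0,\infty)$. Here $|f_{\rm odd}(E)|^2=\sin^2(t'E)$. By (20), its time average in the state $\phi_a$ tends to $1/2$ if $h(a)<u^{-1/2}$, and to $0$ if $h(a)>u^{-1/2}$. Thus (19) and (21) give
$$r\bar{\mathcal T}_t(r)\to\int_0^{u^{-1/2}}h^{-3}\,\mathbb P(h^2\tau>1)\,dh=\tfrac12\mathbb E(\tau-u)_+.\tag{22}$$

We need a dominating bound. Replacing $e^{-it'E}$ by $e^{-it'E}-1$ does not change $\mathcal T$. For any $q>1$ and $t\ge e$, (18) gives
$$\bar{\mathcal T}_t(r)^{1/2}\le C\sum_{\Gamma\text{ dyadic}}\min(1,te^{-\Gamma})\Gamma^{-1}e^{-cr/\Gamma^2}\le C_qr^{-q/2}(\log t)^{q-1}.\tag{23}$$
We also have $\bar{\mathcal T}_t(r)\le\min(N,C/r)$.

For $p>1$, take $q>p$ and substitute $r=u\log^2t/\sigma^2$. Dominated convergence yields
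$$\frac{M_p(t)}{(\log t/\sigma)^{2p-2}}\to\frac p2\int_0^\infty u^{p-2}\,\mathbb E(\tau-u)_+\,du=\frac{\mathbb E\tau^p}{2p-2}.$$

For $p=1$, the ranges $r\le1$ and $r\ge\log^2t$ contribute $O(1)$. In between, $r\bar{\mathcal T}_t(r)$ is bounded. By (22), it tends to $1/6$ whenever $r\to\infty$ and $r/\log^2t\to0$. So $M_1(t)\sim\frac16\log(\log^2t)$. This completes Theorem 2(c).

### Entanglement entropy

Put $\chi=1_{[1,n]}$ and $\chi^c=1-\chi$.

*Lower bound.* The elementary inequality $\mathsf h(u)\ge4(\log2)u(1-u)$ gives
$$S_n\ge4\log2\,\|\chi^cP\chi\|_2^2.$$
Off the diagonal, $P$ connects only opposite sublattices. For odd $d$, there are $\min(|d|,n)+O(1)$ even sites $x$ for which exactly one of $x,x+d$ lies in $[1,n]$. By Theorem 2(b),
$$\mathbb E\|\chi^cP\chi\|_2^2=\sum_{r=1}^n\mathbb E\sum_{|d|\ge r}\|P(d,0)\|_2^2+O(1)\sim\tfrac1{12}\log n.$$

*Upper bound.* Let $P_\Gamma=P1_{I_\Gamma}(H)$ and write $P=\sum_{\Gamma^2<n}P_\Gamma+P'$, with $\Gamma$ dyadic. For any projection $R$, the operators $\chi R\chi$ and $R\chi R$ have the same nonzero eigenvalues. Pinching $P\chi P$ and using concavity of $\mathsf h$ gives
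$$S_n\le\sum_{\Gamma^2<n}\operatorname{tr}\mathsf h(\chi P_\Gamma\chi)+\operatorname{tr}\mathsf h(\chi P'\chi).\tag{24}$$
Since $\mathsf h(u)\le2\sqrt u$, the last term is at most $2\|\chi P'\|_1$. Its mean is bounded by Lemma 5.

Define $\varphi$ on $[0,\frac12]$ by $\varphi(\sqrt{u(1-u)})=\mathsf h(u)$, and extend it by the constant $\log2$. It is Lipschitz and vanishes at zero. By Mirsky's inequality, $\mathcal F(X)=\sum_i\varphi(\mathsf s_i(X))$ is Lipschitz in trace norm. The summand in (24) equals $\mathcal F(\chi^cP_\Gamma\chi)$, whose mean is uniformly bounded by Lemma 6.

Suppose $\Gamma\to\infty$ and $n/\Gamma^2\to\infty$. Restrict $\chi^cP_\Gamma\chi$ to the $KL$-neighbourhood of each end of $[1,n]$. By Lemma 6, replacing it by the direct sum of these two pieces costs at most $Ce^{-cK}$ in mean trace norm.

By Lemma 8, each piece has asymptotically one singular value $1/2$ for every pair of depth in $(1,2)$ that straddles the end and lies in its neighbourhood. The remaining singular values have vanishing sum. Lemma 5 gives uniform integrability. By (19), the mean number of pairs of depth in $(1,2)$ straddling a point is
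$$\int_1^2h^{-3}h^2\,\mathbb E\tau\,dh=\tfrac13\log2.$$
Letting $K\to\infty$, the mean of the summand is at most $\frac23(\log2)^2+o(1)$.

There are $\log n/(2\log2)+O(1)$ summands in (24). Hence $\mathbb ES_n\le(\frac{\log2}3+o(1))\log n$, matching the lower bound. This proves Theorem 2(d). ∎
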